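\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Soliton resolution for NLS with a delta potential]{Soliton Resolution for the NLS Equation with a Delta Potential and Arbitrary Even Data of Finite Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\def\rb{\mathbb{R}}
\def\cb{\mathbb{C}}
\def\ovl{\overline}
\def\mc{\mathcal}
\def\rd{\,\mathrm{d}}
\def\wto{\rightharpoonup}
\def\rad{\mathrm{rad}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
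We prove soliton resolution for the one-dimensional focusing cubic NLS equation with a delta potential of any strength and arbitrary even data in $L^2$. No smallness, weight or spectral condition is imposed. Every solution approaches an exact, possibly infinite, multisoliton in $L^2+L^\infty$, and uniformly if its energy is finite. We find the amplitude of the radiation and show that the mass left over is exactly the mass of the singular inner factor of the scattering function. This mass can be positive for finite-energy data. The same results hold without the potential for all data in $L^2(\rb)$. Our work removes the hypotheses under which Deift and Park, and later Lee and Lenells, obtained the leading-order asymptotics.
\end{abstract}

\maketitle

\section{Introduction}

The focusing nonlinear Schr\"odinger (NLS) equation with a point defect,
\begin{equation}\label{eq:delta}
iu_t+\tfrac12u_{xx}+q\delta_0(x)u+|u|^2u=0,\qquad q\in\rb,
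\end{equation}
is a basic model for the interaction of a solitary wave with an impurity. It has the standing waves $e^{i\lambda^2t/2}v_\lambda$, where
$$v_\lambda(x)=\lambda\sech\big(\lambda|x|+\tanh^{-1}(q/\lambda)\big),\qquad\lambda>|q|.$$
For even data, \eqref{eq:delta} is the NLS equation on $x>0$ with the Robin condition $u_x+qu=0$ at $x=0$, and it is integrable. By a construction of Bikbaev and Tarasov \cite{BT}, $u(x,t)=u^e(|x|,t)$, where the \emph{B\"acklund extension} $u^e$ solves
\begin{equation}\label{eq:nls}
iu_t+\tfrac12u_{xx}+|u|^2u=0,\qquad x\in\rb.
\end{equation}
Both equations are globally well-posed in $L^2$ and conserve mass. This follows from the argument of \cite{Ts} and, for \eqref{eq:delta}, the Strichartz estimates in \cite{HMZ}, \cite{DH}. By a solution we mean the unique solution in $C_tL^2_x\cap L^4_{t,\mathrm{loc}}L^\infty_x$. It depends continuously on its data in $L^2$.

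Holmer and Zworski \cite{HZ} described even perturbations of $v_\lambda$ on a long finite time interval. Deift and Park \cite{DP} found the asymptotics as $t\to\infty$ for even perturbations of size at most $\chi_0|q|^{1/2}$ in the weighted space $H^{1,1}=\{f\in H^1:xf\in L^2\}$. Lee and Lenells \cite{LeL} treated large \emph{generic} data in $H^{1,1}$. Here generic means, in particular, that the scattering function $a(z)$ has no real zeros and only finitely many zeros in $\cb^+$, all simple. For \eqref{eq:nls}, the corresponding theorem is due to Borghese, Jenkins and McLaughlin \cite{BJM}. See also \cite{CP}, \cite{LiL}, \cite{Li} for perturbations of one soliton in weighted spaces, \cite{WCF} for multiple zeros, and \cite{Ka} for an isolated real zero. Genericity is a real restriction: even for Schwartz data the zeros of $a$ can accumulate on $\rb$ \cite{Zh}.

Without weights, we know of no such result for the focusing equation. For the defocusing equation on the line, Chen \cite{Ch} recently identified the asymptotic amplitude for all $L^2$ data, and showed that the usual formula for the phase can fail. For the Benjamin--Ono equation, see \cite{GGM} for soliton resolution and \cite{BKV} for asymptotic stability in $L^2$. For infinite superpositions of KdV solitons, see \cite{Ec}.

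In this paper we treat all data in $L^2$. To state the results we need the scattering data of an $L^2$ solution of \eqref{eq:nls}, which are constructed in Sections \ref{sec:scat} and \ref{sec:multi}. The scattering function is conserved and has the form
\begin{equation}\label{eq:fact}
a(z)=\prod_j\Big(\frac{z-z_j}{z-\ovl{z_j}}\Big)^{d_j}\exp\Big(-i\int_\rb\frac{\rd\mu(s)}{z-s}\Big),\qquad z\in\cb^+.
\end{equation}
The distinct zeros $z_j=\xi_j+i\eta_j$ are the \emph{eigenvalues}, $\mu$ is a positive measure, and $\|u(t)\|_{L^2}^2=2\sum d_j\eta_j+\mu(\rb)$. Write
$$\rd\mu=\nu(s)\rd s+\rd\mu_{\rm s},\qquad \nu=-\tfrac1\pi\log|a|,$$
with $\mu_{\rm s}$ singular. In terms of the reflection coefficient, $\nu=\frac1{2\pi}\log(1+|r|^2)$. For generic data $\mu_{\rm s}=0$. Each $z_j$ carries a \emph{norming function} $\gamma_j(z)$, defined modulo $(z-z_j)^{d_j}$, with $\gamma_j(z_j)\ne0$. A \emph{multisoliton} is a solution with $\mu=0$. There is exactly one multisoliton for each choice of eigenvalues with $\sum d_j\eta_j<\infty$ and of norming functions (Proposition \ref{prop:multi}).

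For $\xi\in\rb$, with $\sgn0=0$, set
\begin{gather*}
\Delta_\xi^\pm(z)=\exp\Big(-\frac i2\int_\rb\frac{1\pm\sgn(s-\xi)}{z-s}\rd\mu(s)\Big),\\
a_\xi^\pm(z)=\Delta_\xi^\pm(z)\prod_{\pm(\xi_j-\xi)>0}\Big(\frac{z-z_j}{z-\ovl{z_j}}\Big)^{d_j}.
\end{gather*}
Thus $a=a_\xi^+a_\xi^-B_\xi$, where $B_\xi$ is the product over the eigenvalues with $\xi_j=\xi$. We attach the following multisolitons to $u$.
\begin{itemize}
\item $U$ has all the eigenvalues $z_j$, with multiplicities $d_j$, and the norming functions $\gamma_j\Delta^-_{\xi_j}/\Delta^+_{\xi_j}$.
\item $U_\xi$ has the eigenvalues with $\xi_j=\xi$ and the norming functions $\gamma_ja^-_\xi/a^+_\xi$. If there are no such eigenvalues, or if $\xi=\pm\infty$, then $U_\xi=0$.
\end{itemize}
If $B_\xi$ has a single simple zero, $U_\xi$ is one soliton of velocity $\xi$. The series $\sum_\xi U_\xi$ converges absolutely in $L^\infty(\rb^2)$. Finally, a \emph{radiation term} is a function
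\begin{equation}\label{eq:rad}
u_\rad(x,t)=t^{-1/2}\sqrt{\nu(x/t)}\;e^{ix^2/(2t)+i\varphi(x,t)},
\end{equation}
where $\varphi(\cdot,t)$ is real and constant on each interval $[k\sqrt t,(k+1)\sqrt t)$, $k\in\mathbb Z$.

\begin{theorem}[Soliton resolution for even data]\label{T:main}
Let $q\in\rb$ and let $u$ solve \eqref{eq:delta} with even data $u_0\in L^2(\rb)$. Let $\mu,\nu,U,U_\xi$ be those of the B\"acklund extension $u^e$. Then $U(|x|,t)$ is an exact solution of \eqref{eq:delta}, and the following hold as $t\to+\infty$.

\noindent\textnormal{(i)} $u(x,t)-U(|x|,t)\to0$ in $L^2+L^\infty$, and in $L^\infty$ if $u_0\in H^1$. Moreover $U(|x|,t)-\sum_{\xi\ge0}U_\xi(|x|,t)\to0$ in $L^\infty$.

\noindent\textnormal{(ii)} There is a radiation term such that
$$\int_\rb\big|u(x,t)-U(|x|,t)-u_\rad(|x|,t)\big|^2\rd x\longrightarrow\mu_{\rm s}(\rb).$$

\noindent\textnormal{(iii)} $u(x,t)-U_0(|x|,t)\to0$ in $L^2_{\rm loc}$, and locally uniformly if $u_0\in H^1$. If $q\ne0$, then $U_0$ has finitely many eigenvalues, and all satisfy $\eta_j>|q|$.

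\noindent\textnormal{(iv)} For every $q$ there is an even $u_0\in H^1$ with $\mu_{\rm s}\ne0$.
\end{theorem}

Near $v_\lambda$, the local picture found in \cite{DP} persists, with the same threshold $|q|^{1/2}$, when $H^{1,1}$ is replaced by $L^2$.

\begin{theorem}[Asymptotic stability in $L^2$]\label{T:ground}
Let $\lambda_0>0$ and $0<\kappa<1$. There are $\chi_0,C>0$, depending only on $\lambda_0$ and $\kappa$, with the following property. Suppose that $0<|q|\le\kappa\lambda_0$, that $u_0$ is even, and that
$$\epsilon=\|u_0-v_{\lambda_0}\|_{L^2}\le\chi_0|q|^{1/2}.$$
Then $U_0$ has a simple eigenvalue $i\lambda_1$ with $|\lambda_1-\lambda_0|\le C\epsilon$. If $q>0$ it has no other. If $q<0$ it has at most one other, $i\lambda_2$, which is simple and satisfies $|q|<\lambda_2\le|q|+C\epsilon^2$. When $i\lambda_1$ is the only eigenvalue of $U_0$, there is a constant $\rho\in\rb$ such that
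$$u(\cdot,t)-e^{i(\lambda_1^2t/2+\rho)}v_{\lambda_1}\to0\quad\text{in }L^2_{\rm loc}.$$
Otherwise $u$ approaches the $2$-soliton $U_0(|x|,t)$ in $L^2_{\rm loc}$.
\end{theorem}

Both theorems rest on the following result, which needs no symmetry.

\begin{theorem}[Soliton resolution on the line]\label{T:line}
Let $u$ solve \eqref{eq:nls} with $u_0\in L^2(\rb)$. As $t\to+\infty$:

\noindent\textnormal{(i)} $u-U\to0$ in $L^2+L^\infty$, and in $L^\infty$ if $u_0\in H^1$. Moreover $U-\sum_\xi U_\xi\to0$ in $L^\infty$.

\noindent\textnormal{(ii)} There is a radiation term with $\|u-U-u_\rad\|_{L^2}^2\to\mu_{\rm s}(\rb)$.

\noindent\textnormal{(iii)} $\int_{\xi t}^\infty|u-U|^2\rd x\to\mu((\xi,\infty))$ for all but countably many $\xi$.
\end{theorem}

\begin{remark}
The decomposition ``multisoliton plus radiation plus $o(1)$ in $L^2$'' therefore holds if and only if $\mu_{\rm s}=0$. Changing the amplitude does not help: by Theorem \ref{T:line}(iii), a relation $|u-U|=t^{-1/2}g(x/t)+o_{L^2}(1)$ forces $\rd\mu=g^2\rd s$. Our example for Theorem \ref{T:main}(iv) is modeled on the rogue waves of infinite order of \cite{BLM}, \cite{BM2}, which have finite mass and decay anomalously slowly.
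\end{remark}

\begin{remark}
We give no rate of convergence and no closed formula for $\varphi$. For generic data in $H^{1,1}$ these are provided by \cite{DP}, \cite{LeL}, \cite{BJM}, and our theorems do not replace those estimates. We do not treat \eqref{eq:delta} with $q\neq0$ and data that are not even.
\end{remark}

We do not solve a Riemann--Hilbert problem. Instead we classify the weak limits of $u(x_n+\cdot,t_n)$, and show that they are multisolitons. The strategy is in the spirit of Remling's theorem \cite{Re} that limits of spatial shifts are reflectionless. We use the Hardy space view of the $SU(2)$ scattering transform (see \cite{AMT}), and an entire transfer matrix, as in \cite{Zh}, \cite{BM1}. The maximum principle removes all of the spectrum off the line $\re z=\lim x_n/t_n$. The main difficulty is an atom of $\mu$ at the foot of this line, and we remove it with a Wronskian identity in the spectral variable.

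The paper is organized as follows. Sections \ref{sec:scat} and \ref{sec:multi} develop scattering theory and multisolitons in $L^2$. Section \ref{sec:limits} classifies the long-time limits, and Section \ref{sec:local} analyzes the radiation. Theorems \ref{T:line}, \ref{T:main} and \ref{T:ground} are proved in Sections \ref{sec:pfline}, \ref{sec:backlund} and \ref{sec:pfground}.

\section{Scattering for Square Integrable Potentials}\label{sec:scat}

We write $\eta=\im z$, $\sigma=\frac12\sigma_3$ and $J=\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$, where $\sigma_1,\sigma_3$ are the usual Pauli matrices. The symbol $|\cdot|$ denotes the Euclidean norm of a vector and the operator norm of a matrix.

Let $\mc A$ be the class of analytic functions $g$ on $\cb^+$ with $|g|\le1$ and $1-g(iy)=O(1/y)$ as $y\to\infty$. Apply Fatou's lemma to $y\log(1/|g(iy)|)$ in the canonical factorization of $g$ (see \cite{Ga}). This shows that $g$ has a unique representation \eqref{eq:fact}, with a finite measure $\mu_g$ and $\sum d_j\eta_j<\infty$. By dominated convergence,
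$$\mass(g):=\lim_{y\to\infty}y(1-g(iy))=2\sum d_j\eta_j+\mu_g(\rb).$$
Zeros and measures add under products. We use two standard facts. First, the measures $\frac1\pi\log(1/|g(s+i\eta)|)\rd s$ have total mass at most $\mass(g)$, and converge weakly to $\mu_g$ as $\eta\downarrow0$. Second,
\begin{equation}\label{eq:atom}
\mu_g(\{\xi\})=\liminf_{Y\to\infty}Y^{-1}\log\big(1/|g(\xi+i/Y)|\big).
\end{equation}
This is the formula for the mean type \cite[Theorem 10]{dB} in the variable $-1/(z-\xi)$.

Let $f\in L^2(\rb)$, $\mc M=\|f\|_{L^2}^2$ and $Q=\bigl(\begin{smallmatrix}0&f\\-\bar f&0\end{smallmatrix}\bigr)$. For $z\in\cb^+$, the \emph{Jost matrix} $m=(m^+,m^-)$ is defined by
\begin{equation}\label{eq:zs}
m_x=iz[\sigma,m]+Qm,\qquad m^+(+\infty)=e_1,\quad m^-(-\infty)=e_2.
\end{equation}
Its first column solves
\begin{equation}\label{eq:volterra}
m_1^+(x)=1-\int_x^\infty fm_2^+,\qquad m_2^+(x)=\int_x^\infty e^{iz(y-x)}\ovl{f(y)}\,m_1^+(y)\rd y.
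\end{equation}
By Young's inequality, $\|m_2^+\|_{L^2(x,\infty)}\le\eta^{-1}\|f\|_{L^2(x,\infty)}\|m_1^+\|_\infty$. So \eqref{eq:volterra} is solved by iteration on any half-line where $\|f\|^2_{L^2(x,\infty)}<\eta$, and the solution extends to $\rb$ by \eqref{eq:zs}. It is analytic in $z$ and real-analytic in $f\in L^2$. Two solutions of the differential equation for $m^+$ have determinant $ce^{-izx}$. Hence every solution bounded at $+\infty$ is a multiple of $m^+$. The column $m^-$ is treated in the same way. From \eqref{eq:zs},
\begin{equation}\label{eq:mono}
\partial_x|m^+|^2=2\eta|m_2^+|^2,\qquad\partial_x|m^-|^2=-2\eta|m_1^-|^2,
\end{equation}
so $0<|m^\pm|\le1$. Then \eqref{eq:volterra} gives $|m_1^+-1|\le\mc M/\eta$ and $|m_2^+|^2\le\mc M/\eta$, and similarly for $m^-$. One more iteration gives
\begin{equation}\label{eq:expand}
y\big(1-m_1^+(x,iy)\big)=\int_x^\infty f\,\ovl{f_y}+O(\mc M^2/y),
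\end{equation}
where $f_y(x)=y\int_0^\infty e^{-ys}f(x+s)\rd s$. Thus $m_1^+(x,\cdot)\in\mc A$, with mass $\int_x^\infty|f|^2$. Likewise $m_2^-(x,\cdot)\in\mc A$, with mass $\int_{-\infty}^x|f|^2$. The scattering function $a=\det m=m_1^+(-\infty,\cdot)$ lies in $\mc A$ and has mass $\mc M$. In particular, $a\equiv1$ only if $f=0$.

\begin{lemma}\label{lem:lower}
Fix $x$ and $\epsilon>0$. There are $C>0$ and $g\in\mc A$ with $\mass(g)<\epsilon$ such that $|m^\pm(x,z)|\ge e^{-C\eta}|g(z)|$ on $\cb^+$. The boundary values satisfy $|m^\pm(x,s)|=1$ for a.e.\ $s\in\rb$.
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, $|\partial_x\log|m^\pm||\le\eta$. So we may take $g=m_1^+(X,\cdot)\,m_2^-(-X,\cdot)$ with $X$ large. It follows that $\int_\rb\log(1/|m^\pm(x,s)|)\rd s\le\pi\epsilon$ for every $\epsilon$.
\end{proof}

\begin{lemma}\label{lem:weak}
Suppose that $f_n\wto\phi$ weakly in $L^2$. Along a subsequence, there are $\alpha_\pm\in\mc A$ such that
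$$m_{f_n}\to m_\phi\diag(\alpha_+,\alpha_-),\qquad a_{f_n}\to\alpha_+\alpha_-a_\phi,$$
locally uniformly on $\rb\times\cb^+$.
\end{lemma}

\begin{proof}
The matrices $m_{f_n}$ are bounded and analytic in $z$. By \eqref{eq:zs} they are locally equicontinuous in $x$. So a subsequence converges, and the limit solves the differential equation with potential $\phi$. Its columns are bounded, so they equal $\alpha_\pm(z)m_\phi^\pm$. The bounds $|m_1^+|\le1$ and $|m_1^+-1|\le C/\eta$ pass to the limit. Letting $x\to+\infty$ gives $\alpha_+\in\mc A$, and similarly $\alpha_-\in\mc A$.
\end{proof}

Now let $u$ solve \eqref{eq:nls}. Let $m(x,t,z)$ be the Jost matrix of $u(\cdot,t)$, and put $m_0=m(0,0,\cdot)$ and $\theta=xz-tz^2/2$.

\begin{lemma}\label{lem:T}
The function $a$ does not depend on $t$. For each $(x,t)$ there is an entire matrix function $T(z)=T(x,t,z)$ with $\det T=1$, $T(\bar z)^*=T(z)^{-1}$ and
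\begin{equation}\label{eq:T}
m(x,t,z)e^{i\theta\sigma}=T(z)\,m_0(z),\qquad z\in\cb^+.
\end{equation}
For $\xi\in\rb$ and $R>0$, with an absolute constant $C$,
\begin{equation}\label{eq:Tbound}
\sup_{|z-\xi|\le R/2}\log|T|\le C\Big(1+\sup_{|z-\xi|\le R}|\im\theta|+\log\frac1{|a(\xi+2iR)|}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For Schwartz solutions, it is classical that $a$ is conserved and that $me^{i\theta\sigma}$ solves both equations of the Lax pair \cite{ZS}, \cite{FT}. We take for $T$ the fundamental solution of the pair with $T(0,0,z)=I$. It has the stated symmetry. By \eqref{eq:T}, $|T|\le2e^{|\im\theta|/2}/|a|$ on $\cb^+$.

The function $\log|T|$ is nonnegative, subharmonic and even in $\im z$. So the left side of \eqref{eq:Tbound} is at most four times the mean of $\log|T|$ over the upper half of the disc $|z-\xi|\le R$. The function $G=\log(1/|a|)$ is nonnegative and superharmonic. Poisson's inequality in the half-plane $\im z>y$ gives
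$$\int_{\xi-R}^{\xi+R}G(s+iy)\rd s\le CR\,G(\xi+2iR),\qquad0<y<R.$$
This proves \eqref{eq:Tbound}. For $L^2$ data, approximate by Schwartz data. The Jost matrices converge, and by \eqref{eq:Tbound} the matrices $T$ form a normal family. All the assertions pass to the limit.
\end{proof}

Set $p^+=m^+(m_0^-)^{\mathsf T}$ and $p^-=m^-(m_0^+)^{\mathsf T}$. These are matrices of rank one, with $|p^\pm|=|m^\pm||m_0^\mp|\le1$. Multiply \eqref{eq:T} on the right by $Jm_0^{\mathsf T}$ and use $m_0Jm_0^{\mathsf T}=aJ$. This gives the identity on which the paper rests:
\begin{equation}\label{eq:key}
e^{i\theta/2}p^+-e^{-i\theta/2}p^-=a\,TJ.
\end{equation}

We also need equicontinuity, which follows from the conservation of $a$ as in \cite{KVZ}. Letting $x\to-\infty$ in \eqref{eq:expand} and using Plancherel's theorem, we get
\begin{equation}\label{eq:equi}
\begin{aligned}
\|u(t)-u(t)_y\|_{L^2}^2&=\int_\rb\frac{k^2|\hat u(k,t)|^2}{y^2+k^2}\rd k\\
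&=\mc M-y\re(1-a(iy))+O(\mc M^2/y).
\end{aligned}
\end{equation}
The right side tends to $0$ as $y\to\infty$, uniformly in $t$.

\section{Multisolitons}\label{sec:multi}

Write $F\equiv G$ at $z_j$ if $F-G=O((z-z_j)^{d_j})$. We have $\det m_0\equiv0$ at $z_j$, and neither column of $m_0$ vanishes. Hence $m_0^+\equiv\gamma_jm_0^-$ for a scalar function $\gamma_j$ with $\gamma_j(z_j)\ne0$, unique modulo $(z-z_j)^{d_j}$. This is the norming function. By \eqref{eq:T},
\begin{equation}\label{eq:norming}
e^{i\theta}m^+\equiv\gamma_jm^-\quad\text{at }z_j,\text{ for all }(x,t).
\end{equation}

\begin{lemma}\label{lem:rigid}
\textnormal{(a)} Let $N=(N^+,N^-)$ and $\tilde N$ be analytic near $z_j$, and let $\det\tilde N$ vanish there to order exactly $d_j$. If $N^+\equiv\Gamma N^-$ and $\tilde N^+\equiv\Gamma\tilde N^-$ for the same $\Gamma$, then $N\tilde N^{-1}$ is analytic at $z_j$.

\noindent\textnormal{(b)} Let $N,\tilde N$ be analytic on $\cb^+$, with columns of length at most $1$, and let both tend to $I$ as $z\to i\infty$. Suppose that $\det N=\det\tilde N=B$ is a Blaschke product and that $N\tilde N^{-1}$ has no poles. Then $N$ is unitary a.e.\ on $\rb$, and $N=\tilde N$.
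\end{lemma}

\begin{proof}
For (a), note that $N\adj\tilde N=\big(N^+(\tilde N^-)^{\mathsf T}-N^-(\tilde N^+)^{\mathsf T}\big)J^{-1}\equiv0$.

For (b), equality holds a.e.\ on $\rb$ in Hadamard's inequality, so $N$ and $\tilde N$ are unitary there. The function $E=N\adj\tilde N/B$ is bounded, because dividing out a Blaschke product preserves $H^\infty$. Its boundary values are unitary, so $|E|\le1$. As $\det E=1$, $E$ is unitary throughout $\cb^+$. Being analytic, it is constant, and so $E=I$.
\end{proof}

\begin{proposition}\label{prop:multi}
Let distinct points $z_j\in\cb^+$, multiplicities $d_j$ with $\sum d_j\eta_j<\infty$, and norming functions $\gamma_j$ be given. There is a unique multisoliton $U$ with these data. It satisfies $|U|\le\sum d_j\eta_j$, and it is uniformly continuous in $x$, uniformly in $t$. Moreover,
\begin{equation}\label{eq:tight}
\lim_{\delta\downarrow0}\ \sup_t\int_{\{|U(\cdot,t)|\le\delta\}}|U(x,t)|^2\rd x=0.
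\end{equation}
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{eq:norming} and Lemma \ref{lem:rigid}.

\emph{Step 1 (Finite multisolitons).} Starting from $u=0$, we add eigenvalues one at a time. Let $u$ be a Schwartz multisoliton whose scattering function vanishes to order $d<d_j$ at $z_j$, and suppose that \eqref{eq:norming} holds to order $d$. Then
$$h=\lim_{z\to z_j}(z-z_j)^{-d}\big(e^{i\theta/2}m^+-\gamma_je^{-i\theta/2}m^-\big)=T(z_j)h(0,0)$$
solves the Lax pair at $z_j$. Its determinants with $m^\pm(z_j)$ are nonzero multiples of $\lim a(z)/(z-z_j)^d$. So $h$ grows exponentially at both ends of the line. Let $\Pi$ be the orthogonal projection onto $h$. It tends to $\diag(0,1)$ as $x\to+\infty$ and to $\diag(1,0)$ as $x\to-\infty$. By the classical Darboux transformation (see \cite{FT} or the appendix of \cite{DP}), $u'=u-2\eta_j\Pi_{12}$ is a Schwartz solution with Jost matrix
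$$m'=\Big(I-\Pi+\frac{z-z_j}{z-\ovl{z_j}}\,\Pi\Big)m.$$
The new factor annihilates $h$ at $z_j$. Hence \eqref{eq:norming} now holds to order $d+1$ at $z_j$, and it is preserved at the other eigenvalues. Also $|u'-u|\le\eta_j$.

\emph{Step 2 (The limit).} The multisolitons $U^{(n)}$ produced in this way converge uniformly on $\rb^2$ to a function $U$ with $|U|\le\sum d_j\eta_j$. Each $U^{(n)}(t)$ is bounded in $H^1$ uniformly in $t$, by conservation of mass and energy. This gives the uniform continuity of $U$.

The sequence is bounded in $L^2$. Apply Lemma \ref{lem:weak} at $t=0$. The limit $N=m_U\diag(\alpha_+,\alpha_-)$ has determinant $B$, the full Blaschke product, and satisfies \eqref{eq:norming}. So $\alpha_\pm$ are Blaschke products whose zeros are among the $z_j$. If one column of $N$ vanished at $z_j$, both would. Then $\det N=\det(N^+-\gamma_je^{-i\theta}N^-,N^-)$ would vanish to order $d_j+1$, which is false. Hence $\alpha_\pm=1$ and $a_U=B$.

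It follows that $\|U(0)\|_{L^2}=\lim\|U^{(n)}(0)\|_{L^2}$, so $U^{(n)}(0)\to U(0)$ in $L^2$. Therefore $U$ is the solution with data $U(0)$, and it has the required scattering data.

\emph{Step 3 (Proof of \eqref{eq:tight}).} Fix $t$, and suppose that $B(z)\ne0$. The Green's function of $\partial_x-iz\sigma-Q$ is built from the solutions $m^\pm e^{\pm ixz/2}$, and is bounded by $e^{-\eta|x-y|/2}/|B(z)|$. So the inverse of this operator has norm at most $4/(\eta|B(z)|)$ on $L^2$. A zero of $a_f$ at $z$ would give an $L^2$ null vector for the potential $f$. Hence $a_f(z)\ne0$ whenever $f\in L^2$ and $4\|f-U(t)\|_\infty<\eta|B(z)|$.

Given $\epsilon>0$, choose finitely many small disjoint circles, avoiding the zeros of $B$, around enough of the eigenvalues. We can arrange that any function in $\mc A$ with as many zeros as $B$ inside each circle has mass greater than $\mass(B)-\epsilon$. Let $f_s=U-sU\mathbf 1_{\{|U|\le\delta\}}$ for $0\le s\le1$. For $\delta$ small, independently of $t$, $a_{f_s}$ has no zeros on the circles. By the argument principle, $a_{f_1}$ has as many zeros inside them as $B$. Thus $\|f_1\|_{L^2}^2>\|U\|_{L^2}^2-\epsilon$.
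\end{proof}

\section{Long-time Limits}\label{sec:limits}

In this section $t_n\to+\infty$ and $x_n/t_n\to\xi\in[-\infty,\infty]$. For finite $\xi$ we put $y_n=x_n-\xi t_n$. Passing to a subsequence, we may assume by Lemma \ref{lem:weak} that
$$u(x_n+\cdot,t_n)\wto\phi,\qquad m(x_n+\cdot,t_n,\cdot)\to m_\phi\diag(\alpha_+,\alpha_-).$$
Then $a=\alpha_+\alpha_-a_\phi$. We evaluate $\theta$, $T$ and $p^\pm$ at $(x_n,t_n)$. Thus $p^\pm\to p^\pm_\infty$, where
\begin{equation}\label{eq:pinf}
|p_\infty^\pm(z)|=|\alpha_\pm(z)|\,|m_\phi^\pm(0,z)|\,|m_0^\mp(z)|.
\end{equation}

\begin{proposition}\label{prop:limits}
The function $a_\phi$ is a Blaschke product whose zeros lie on $\re z=\xi$. If $\xi=\pm\infty$, or if $|y_n|/\log t_n\to\infty$, then $\phi=0$. If $y_n=O(\log t_n)$, then $\alpha_\pm=a_\xi^\pm B_\pm$, where $B_\pm$ are Blaschke products and $B_+B_-a_\phi=B_\xi$.
\end{proposition}

\begin{proof}
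\emph{Step 1 (The spectrum off the line $\re z=\xi$).} Let $D\subset\cb^+$ be a half-disc whose diameter $I$ is a compact subinterval of $(\xi,\infty)$. Since $\im\theta=\eta(x_n-t_n\re z)$, on $D$ we have $|e^{-i\theta}|\le1$ for large $n$, and $e^{-i\theta}\to0$. By \eqref{eq:key}, the entire function
$$e^{-i\theta/2}TJ=(p^+-e^{-i\theta}p^-)/a$$
has norm $1$ on $I$ and norm at most $2/|a|$ on the arc.

Let $H$ be the Poisson integral in $D$ of the function equal to $\log(2/|a|)$ on the arc and to $0$ on $I$. It is finite, since it is dominated by the positive superharmonic function $\log(2/|a|)$. It tends to $0$ locally uniformly at interior points of $I$, and it does not depend on $n$. The maximum principle gives $|e^{-i\theta/2}TJ|\le e^H$ in $D$. Let $n\to\infty$ and use \eqref{eq:pinf}. With $b=a/\alpha_+=\alpha_-a_\phi$, we get
$$|m_\phi^+(0,z)|\,|m_0^-(z)|\le|b(z)|e^{H(z)},\qquad z\in D.$$
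So $b$ has no zeros in $D$. By Lemma \ref{lem:lower},
$$\log(1/|b|)\le\log(1/|g|)+C\eta+H\quad\text{in }D,$$
where $g\in\mc A$ has arbitrarily small mass. Integrate along a horizontal segment and let $\eta\downarrow0$. This shows that $\mu_b$ vanishes on the interior of $I$.

Thus $\alpha_+$ contains all the zeros of $a$, and all of $\mu$, to the right of $\xi$. In the same way, using $e^{i\theta/2}TJ$, we see that $\alpha_-$ contains everything to the left of $\xi$. If $\xi=\pm\infty$, it follows that $a_\phi=1$ and $\phi=0$. From now on $\xi$ is finite and $c=\mu(\{\xi\})$.

\emph{Step 2 (The atom does not stay in $a_\phi$).} Use the variable $w=-1/(z-\xi)\in\cb^+$, and let a prime denote $\partial_w$. Then $|a|\le e^{-c\im w}$, and
$$\theta=\theta|_{z=\xi}-\frac{y_n}w-\frac{t_n}{2w^2},\qquad\theta'=\frac{t_n}{w^3}\Big(1+\frac{y_nw}{t_n}\Big).$$
Let $\ell$ be a linear functional on $2\times2$ matrices, of norm $1$ for the Hilbert--Schmidt norm. Put $F_\pm=\ell(p^\pm)$ and $G=e^{i\theta}F_+-F_-$. We have $|F_\pm|\le1$ on $\cb^+$.

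The half-plane $\im w\ge1$ corresponds to a bounded set in the $z$-plane. So \eqref{eq:key} gives $|G|\le C_ne^{-c\im w}$ there, with a constant that depends on $n$. By Cauchy's estimate, on $\im w\ge2$ the same kind of bound holds for $G'$, and $|F_\pm'|\le\frac12$. Consider the Wronskian
\begin{align*}
W&=F_+'F_--F_+F_-'+i\theta'F_+F_-\\
&=F_+G'-(F_+'+i\theta'F_+)G.
\end{align*}
The second expression shows that $e^{-icw}W$ is bounded on $\im w\ge2$. The first shows that $|W|\le t_n$ there for large $n$, because $y_n=o(t_n)$. By the Phragm\'en--Lindel\"of principle, $|W|\le t_ne^{c(2-\im w)}$. The constant $C_n$ has now disappeared. Dividing by $t_n$, we obtain
\begin{equation}\label{eq:wronsk}
\Big|1+\frac{y_nw}{t_n}\Big|\,|F_+F_-|\le|w|^3\big(t_n^{-1}+e^{c(2-\im w)}\big),\qquad\im w\ge2.
\end{equation}

For any two vectors in a Hilbert space, some unit functional $\ell$ makes the product of its two values at least half the product of their norms in modulus. Hence, letting $n\to\infty$ at $w=iY$,
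$$|p_\infty^+|\,|p_\infty^-|\le2Y^3e^{c(2-Y)}\quad\text{at }z=\xi+i/Y,\quad Y\ge2.$$
By \eqref{eq:pinf} and Lemma \ref{lem:lower}, the left side is at least $e^{-C/Y}|\alpha_+\alpha_-g|$, with $\mass(g)$ arbitrarily small. So \eqref{eq:atom} shows that $\alpha_+\alpha_-$ contains the whole atom $c$. With Step 1, this proves that $a_\phi$ is a Blaschke product with zeros on $\re z=\xi$.

\emph{Step 3 (The case $|y_n|/\log t_n\to\infty$).} We may assume that $y_n$ has a fixed sign, say $y_n>0$. If $\xi_j=\xi$, the $k$th $z$-derivative of $e^{i\theta}$ at $z_j$ is $O(t_n^ke^{-\eta_jy_n})$, which tends to $0$. By \eqref{eq:norming}, $\alpha_-m_\phi^-\equiv0$ at $z_j$. So $\alpha_-$ vanishes there to order $d_j$. Thus $a_\phi$ has no zeros, and $\phi=0$. For $y_n<0$, use $e^{-i\theta}$ and $\alpha_+$.

\emph{Step 4 (If $y_n=O(\log t_n)$, the atom splits evenly).} Write $F^\#(w)=\ovl{F(-\bar w)}$. Then $e^{i\theta}(e^{i\theta})^\#=e^{-2iy_n/w}$, so
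$$K:=e^{-2iy_n/w}F_+F_+^\#-F_-F_-^\#=G\,(e^{i\theta}F_+)^\#+F_-G^\#.$$
Hence $e^{-icw}K$ is bounded on $\im w\ge1$. Let $Y_0=(\log t_n)^{1/2}$ and $L=(\log t_n)^{2/3}$. On $\im w\ge Y_0$ we have $|e^{\pm2iy_n/w}|\le e^{CY_0}$. By Phragm\'en--Lindel\"of again,
$$|K|\le2e^{CY_0}e^{c(Y_0-\im w)},\qquad\im w\ge Y_0.$$
So $|K|\le e^{-cL+o(L)}$ on the segment $\Sigma=\{\im w=L,\ |\re w|\le L^2\}$. By \eqref{eq:wronsk}, $F_+F_-$ and $F_+^\#F_-^\#$ obey the same bound on $\Sigma$.

If two numbers have difference at most $\delta$ and product at most $\delta^2$ in modulus, then both are at most $2\delta$ in modulus. Applying this to the two terms of $K$, we get $|F_\pm F_\pm^\#|\le e^{-cL+o(L)}$ on $\Sigma$. Also $|F_\pm F_\pm^\#|\le1$ on the strip $0<\im w<L$. Seen from a fixed point $iY$, the harmonic measure of $\Sigma$ in this strip is $(1+o(1))Y/L$. The two-constants theorem gives $|F_\pm(iY)|^2\le e^{-cY+o(1)}$.

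As $\ell$ is arbitrary, $|p_\infty^\pm|\le e^{-cY/2}$ at $z=\xi+i/Y$. Arguing as at the end of Step 2, each of $\alpha_\pm$ has an atom of size at least $c/2$ at $\xi$, and hence exactly $c/2$. With Step 1, this proves the last assertion.
\end{proof}

\begin{proposition}\label{prop:compare}
If $t_n\to+\infty$ and $x_n/t_n\to\xi\in[-\infty,\infty]$, then
$$(u-U_\xi)(x_n+\cdot,t_n)\wto0,\qquad U_{\xi'}(x_n+\cdot,t_n)\wto0\quad(\xi'\ne\xi).$$
If $\xi$ is finite and $y_n=O(\log t_n)$, then for each $z$ with $a(z)\ne0$,
\begin{equation}\label{eq:mcompare}
m(x_n,t_n,z)\diag(a_\xi^+,a_\xi^-)^{-1}-m_{U_\xi}(x_n,t_n,z)\to0.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to argue along subsequences. The claim about $U_{\xi'}$ is Proposition \ref{prop:limits} applied to $U_{\xi'}$. Let $\phi$ and $\tilde\phi$ be the weak limits of the translates of $u$ and $U_\xi$. If $\xi$ is infinite, or $|y_n|/\log t_n\to\infty$, both vanish.

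Suppose then that $y_n=O(\log t_n)$. At the points $(x_n+x,t_n)$, the matrices $m\diag(a_\xi^+,a_\xi^-)^{-1}$ and $m_{U_\xi}$ converge to
$$N=m_\phi\diag(B_+,B_-),\qquad\tilde N=m_{\tilde\phi}\diag(\tilde\alpha_+,\tilde\alpha_-).$$
Both limits have determinant $B_\xi$ and columns of length at most $1$, and both tend to $I$ as $z\to i\infty$. By the definition of $U_\xi$, the two matrices satisfy the same relation \eqref{eq:norming} at each zero of $B_\xi$, for every $n$. By Lemma \ref{lem:rigid}(a) their ratio is analytic there. The ratios converge uniformly on a small circle around the zero, so $N\tilde N^{-1}$ is analytic there too. By Lemma \ref{lem:rigid}(b), $N=\tilde N$ for every $x$. This gives \eqref{eq:mcompare}, and the differential equation \eqref{eq:zs} gives $\phi=\tilde\phi$.
\end{proof}

\section{The Localized Problem}\label{sec:local}

We now magnify the spectral plane by $\sqrt t$ near a typical real point. The limit is the parabolic cylinder model, which we analyze by the Liouville argument of Its \cite{It} (see also \cite[Section 6]{DP}). Rescaling at almost every point of the spectrum is also the starting point of \cite{Po}. Set
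$$f_t(s)=\sqrt t\,e^{-its^2/2}u(ts,t),\qquad\text{so that }\|f_t\|_{L^2}^2=\mc M.$$
Call $\xi\in\rb$ \emph{regular} if $m_0$ has a nontangential limit $m_0(\xi)$ with unit columns and with determinant $a(\xi)\ne0$. By Lemma \ref{lem:lower}, almost every $\xi$ is regular.

\begin{lemma}\label{lem:local}
Let $\xi$ be regular and $t_n\to+\infty$. Suppose that $f_{t_n}(\xi+X/\sqrt{t_n})\wto f(X)$ weakly in $L^2(-1,1)$. Then $f$ is constant and $|f|^2=\nu(\xi)$.
\end{lemma}

\begin{proof}
\emph{Step 1 (The limit).} Put $t=t_n$, $x=\xi t+\sqrt tX$ and $z=\xi+\zeta/\sqrt t$. Then $\theta=\theta_0+\vartheta$, where $\theta_0=x\xi-t\xi^2/2$ is real and $\vartheta=X\zeta-\zeta^2/2$. The matrix $\mc T_n=e^{-i\theta_0\sigma}T$ solves $\partial_X\mc T_n=(i\zeta\sigma+Q_n)\mc T_n$, with potential $e^{iX^2/2}f_t(\xi+X/\sqrt t)$.

By \eqref{eq:Tbound} with radius $R/\sqrt t$, the $\mc T_n$ are locally bounded on $[-1,1]\times\cb$. So a subsequence converges locally uniformly to a matrix $\mc T$. It is entire in $\zeta$, satisfies $\mc T(\bar\zeta)^*=\mc T(\zeta)^{-1}$, and solves $\mc T_X=(i\zeta\sigma+Q)\mc T$ with potential $V=e^{iX^2/2}f$. For $\zeta\in\cb^+$, \eqref{eq:T} gives
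$$N:=\mc T\,m_0(\xi)\,e^{-i\vartheta\sigma}=\lim e^{-i\theta_0\sigma}m\,e^{i\theta_0\sigma}.$$
So $N$ has columns of length at most $1$, and $\det N=a(\xi)$. Hence $N^{-1}$ is bounded and $N_\zeta=O(1/\im\zeta)$ on $\cb^+$. Also $N_X=i\zeta[\sigma,N]+QN$. Integrating the off-diagonal entries of this equation from $X=\pm1$, as in \eqref{eq:volterra}, shows that $N_{12},N_{21}\to0$ as $\zeta\to i\infty$, for $|X|<1$.

\emph{Step 2 ($f$ is constant).} The entire function
\begin{equation}\label{eq:Lambda}
\Lambda=\mc T_\zeta\mc T^{-1}=N_\zeta N^{-1}+i(X-\zeta)N\sigma N^{-1}
\end{equation}
is traceless and satisfies $\Lambda(\bar\zeta)^*=-\Lambda(\zeta)$. Thus $|\Lambda|\le C(1+|\zeta|+1/|\im\zeta|)$ on $\cb$. Since $\log|\Lambda|$ is subharmonic, averaging over unit discs gives $|\Lambda|\le C(1+|\zeta|)$. So $\Lambda$ is linear in $\zeta$. Letting $\zeta\to i\infty$ gives $\Lambda=-i\zeta\sigma+\Lambda_0(X)$.

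Now $\Lambda$ is absolutely continuous in $X$, and $\Lambda_X=i\sigma+[i\zeta\sigma+Q,\Lambda]$. The coefficient of $\zeta$ gives $\Lambda_0=-Q+i\tau(X)\sigma$ for a scalar function $\tau$. The $(1,1)$ entry of $N_\zeta=\Lambda N-i(X-\zeta)N\sigma$ then reads
$$\partial_\zeta N_{11}=\tfrac i2(\tau-X)N_{11}-VN_{21}.$$
Letting $\zeta\to i\infty$, we find $\tau=X$. The constant term of the equation for $\Lambda_X$ now gives $V_X=iXV$. So $f$ is constant.

\emph{Step 3 (The modulus).} Take $X=0$. Then $N_\zeta=-i\zeta[\sigma,N]-QN$. On closed subsectors of $\cb^+$ we have $N_\zeta=O(1/|\zeta|)$, and so
$$N_{12}=O(|\zeta|^{-1}),\qquad N_{21}=i\bar fN_{11}/\zeta+O(|\zeta|^{-2}).$$
Hence $\partial_\zeta\log N_{11}=-fN_{21}/N_{11}=-i|f|^2/\zeta+O(|\zeta|^{-2})$. It follows that, along the ray $\arg\zeta=\omega\in(0,\pi)$,
$$|N^+|\to h(\omega):=ke^{|f|^2\omega},\qquad|N^-|\to|a(\xi)|/h(\omega),$$
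for a constant $k>0$. In particular $|a(\xi)|\le h\le1$.

As in \eqref{eq:key},
$$e^{-i\vartheta/2}\mc TJ=\big(N^+m_0^-(\xi)^{\mathsf T}-e^{-i\vartheta}N^-m_0^+(\xi)^{\mathsf T}\big)/a(\xi).$$
This has norm at most $2/|a(\xi)|$ in the first quadrant, and norm $1$ on $\rb^+$. By the two-constants theorem, $h(\omega)/|a(\xi)|\le(2/|a(\xi)|)^{2\omega/\pi}$ for $\omega<\pi/2$. So $h(0)=|a(\xi)|$. The same argument for $e^{i\vartheta/2}\mc TJ$ in the second quadrant gives $h(\pi)=1$. Therefore $e^{-\pi|f|^2}=|a(\xi)|$.
\end{proof}

Let $\mc E_t$ denote averaging over the intervals $[k/\sqrt t,(k+1)/\sqrt t)$. Define $u_\rad$ by \eqref{eq:rad} with $\varphi(x,t)=\arg(\mc E_tf_t)(x/t)$, where $\arg0=0$.

\begin{proposition}\label{prop:rad}
For $\Omega=\rb$ or $\rb^+$, we have $\int_\Omega u\,\ovl{u_\rad}\rd x\to\int_\Omega\nu$ as $t\to+\infty$.
\end{proposition}

\begin{proof}
Let $I_t(\xi)=\int_{-1}^1|f_t(\xi+X/\sqrt t)|^2\rd X$. Then $\int I_t=2\mc M$, so the set $\{I_t>K\}$ has measure at most $2\mc M/K$. By Lemma \ref{lem:local} and weak compactness, for each $K$ and each regular $\xi$,
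$$\big(|\mc E_tf_t(\xi)|-\sqrt{\nu(\xi)}\big)\mathbf 1_{\{I_t(\xi)\le K\}}\to0.$$
Hence $|\mc E_tf_t|\to\sqrt\nu$ locally in measure. Being bounded in $L^2$, it also converges weakly. Since $\mc E_t\sqrt\nu\to\sqrt\nu$ in $L^2$,
\begin{align*}
\int_\Omega u\,\ovl{u_\rad}\rd x&=\int_\Omega f_te^{-i\arg\mc E_tf_t}\,\mc E_t\sqrt\nu\rd s+o(1)\\
&=\int_\Omega|\mc E_tf_t|\sqrt\nu\rd s+o(1)\longrightarrow\int_\Omega\nu.\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem \ref{T:line}}\label{sec:pfline}

(i) The multisolitons $U_\xi$ attached to the solution $U$ are the same as those attached to $u$. This is immediate from the definitions. Apply Proposition \ref{prop:compare} to $u$ and to $U$, and recall that $\sum U_\xi$ converges uniformly. For all sequences $x_n\in\rb$ and $t_n\to+\infty$, the translates by $x_n$ of $u-U$ and of $U-\sum U_\xi$ at time $t_n$ then tend to $0$ as distributions.

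A bounded, uniformly equicontinuous family with this property tends to $0$ in $L^\infty$. By Proposition \ref{prop:multi}, this applies to $U-\sum U_\xi$. If $u_0\in H^1$ it also applies to $u-U$, since $u$ stays bounded in $H^1$. In general it applies to a smooth cutoff of $u-U$ to frequencies $|k|\le K$. By \eqref{eq:equi} for $u$ and $U$, the rest is small in $L^2$ for large $K$, uniformly in $t$. This proves (i).

(ii) By \eqref{eq:tight}, $U(t)$ is the sum of a function that is small in $L^2$ and one that is bounded in $L^1\cap L^2$, uniformly in $t$. Both $u-U$ and $u_\rad$ are bounded in $L^2$ and tend to $0$ in $L^2+L^\infty$. For $u_\rad$, split $\sqrt\nu$ into a bounded part and a part that is small in $L^2$. Consequently
\begin{equation}\label{eq:orth}
\int_\rb|U|\,\big(|u-U|+|u_\rad|\big)\rd x\to0.
\end{equation}
With Proposition \ref{prop:rad}, this gives, for $\Omega=\rb$ or $\rb^+$,
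\begin{equation}\label{eq:pyth}
\|u-U-u_\rad\|_{L^2(\Omega)}^2=\|u\|_{L^2(\Omega)}^2-\|U\|_{L^2(\Omega)}^2-\int_\Omega\nu+o(1).
\end{equation}
For $\Omega=\rb$, the right side tends to $\mu(\rb)-\int\nu=\mu_{\rm s}(\rb)$.

(iii) Suppose that $\xi$ is neither an atom of $\mu$ nor one of the $\xi_j$. By \eqref{eq:mcompare}, $m_1^+(\xi t,t,iy)\to a_\xi^+(iy)$ for each large $y$. By \eqref{eq:expand} and \eqref{eq:equi}, $y(1-m_1^+(x,t,iy))\to\int_x^\infty|u|^2$ as $y\to\infty$, uniformly in $(x,t)$. Hence $\int_{\xi t}^\infty|u|^2\to\mass(a_\xi^+)$. Subtract the same statement for $U$, and use \eqref{eq:orth}. \qed

\section{The B\"acklund Extension and the Proof of Theorem \ref{T:main}}\label{sec:backlund}

We recall the following facts from \cite[Section 4]{DP}; they go back to \cite{BT}. For $f\in L^1_{\rm loc}$, the equation
\begin{equation}\label{eq:P}
P_x=(Q-i[\sigma,P])P-PQ,\qquad P(0)=-iq\sigma_3,
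\end{equation}
has a global solution. It is traceless and anti-Hermitian, and $P^2=-q^2I$. It is conjugate to $P(0)$ by solutions of the linear system, so it depends continuously on $f\in L^1_{\rm loc}$. Put $\tilde f=\mc B_qf=f-iP_{12}$. Multiplication by $z+P$ takes solutions of $\psi_x=(iz\sigma+Q)\psi$ to solutions of the same system for $\tilde f$.

The B\"acklund extension of a function $f$ on $\rb^+$ is defined by $f^e(x)=f(x)$ and $f^e(-x)=\tilde f(x)$ for $x>0$. The functions obtained in this way are exactly the \emph{$q$-symmetric} ones, those with $f(-x)=\mc B_qf(x)$ on $\rb$. For them $P(-x)=\sigma_3P(x)\sigma_3$, and $f'(0)+qf(0)=0$ if $f\in C^1$. The map $\mc B_q$ preserves $H^{1,1}(\rb^+)$. If $u_0\in H^{1,1}$ is even and $u^e$ solves \eqref{eq:nls} with data $u_0^e$, then $u^e(t)$ is $q$-symmetric for all $t\ge0$, and $u^e(|x|,t)$ solves \eqref{eq:delta}. For $q=0$ all of this is trivial.

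\begin{lemma}\label{lem:ext}
Let $f\in L^2(\rb^+)$. Then $P(x)\to-i\beta\sigma_3$ as $x\to+\infty$, where $\beta=\pm q$, and
\begin{equation}\label{eq:mass}
\|f^e\|_{L^2(\rb)}^2=2\|f\|_{L^2(\rb^+)}^2+q-\beta.
\end{equation}
If $f\in H^1(\rb^+)$, then $f^e\in H^1(\rb)$. For every even $u_0\in L^2$, $u^e(t)$ is $q$-symmetric for $t\geq0$, with $\beta$ independent of $t$, and $u^e(|x|,t)$ solves \eqref{eq:delta}.
\end{lemma}

\begin{proof}
Write $P_{11}=-ib(x)$, so that $|b|\le|q|$ and $b(0)=q$. Equation \eqref{eq:P} reads
$$b'=|f|^2-|\tilde f|^2,\qquad(\tilde f-f)'=b\,(\tilde f+f),\qquad(\tilde f-f)(0)=0.$$
The first equation shows that $\tilde f\in L^2$ and that $b$ has a limit $\beta$. It also gives \eqref{eq:mass}. The second shows that $\tilde f-f\in H^1$. So $P_{12}\to0$ and $\beta^2=q^2$, and the claim about $H^1$ follows.

Next we find $f_k\in H^{1,1}(\rb^+)$ with $f_k^e\to f^e$ in $L^2(\rb)$. If $\beta=-|q|$, take any $f_k\to f$ in $L^2$. Then $\tilde f_k\to\tilde f$ in $L^2_{\rm loc}$, and $\limsup\|\tilde f_k\|_{L^2}\le\|\tilde f\|_{L^2}$ by \eqref{eq:mass}. So the convergence holds in $L^2$. If $\beta=|q|$, note that $-P$ solves \eqref{eq:P} for the potential $\tilde f$ and the parameter $-q$. Thus $f=\mc B_{-q}\tilde f$, and the limit for this transformation is $-|q|$. So we may approximate $\tilde f$ instead and apply $\mc B_{-q}$.

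The last assertions now follow from the $H^{1,1}$ case and the continuity of both flows in $L^2$. The constancy of $\beta$ follows from \eqref{eq:mass} and conservation of mass.
\end{proof}

Let $m$ and $a$ now refer to $u^e$. Write
$$g^\#(z)=\ovl{g(-\bar z)},\qquad\hat m(x,t,z)=\sigma_1\ovl{m(-x,t,-\bar z)}\,\sigma_1.$$
The operation $m\mapsto\hat m$ is multiplicative, and $\hat m$ is the Jost matrix of $u^e(-x,t)$. Comparing the columns at $x=\pm\infty$ gives
\begin{equation}\label{eq:sym}
(z+P)\,m=\hat m\,(z-i\beta\sigma_3).
\end{equation}
Taking determinants, $a=a^\#$. So $\mu$ is even, and the eigenvalues are symmetric under $z\mapsto-\bar z$. Let $m_0^+=(A_1,A_2)^{\mathsf T}$. The first column of \eqref{eq:sym} at $x=t=0$ expresses $m_0^-$ through $m_0^+$, and yields (cf.\ \cite[Section 4]{DP})
\begin{equation}\label{eq:aA}
(z-i\beta)a=(z-iq)A_1A_1^\#-(z+iq)A_2A_2^\#.
\end{equation}

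\begin{lemma}\label{lem:Usym}
$U(\cdot,t)$ is $q$-symmetric for $t\ge0$, with the same $\beta$ as $u^e$.
\end{lemma}

\begin{proof}
Let $D_\xi=\diag(\Delta_\xi^+,\Delta_\xi^-)$ and $E_\xi=mD_\xi^{-1}m_U^{-1}$. Then $\det E_\xi=1$. By Lemma \ref{lem:rigid}(a), $E_\xi$ is analytic at the eigenvalues with real part $\xi$. Since $\mu$ is even, $\widehat{D_{-\xi}}=D_\xi$. So \eqref{eq:sym} gives, for every $\xi$,
\begin{equation}\label{eq:R}
R:=\hat m_U(z-i\beta\sigma_3)m_U^{-1}=\big(\widehat{E_{-\xi}}\big)^{-1}(z+P)E_\xi.
\end{equation}
Choosing $\xi=\xi_j$ shows that $R$ has no pole at $z_j$. As $\det m_U$ is a Blaschke product, $R/(z+i)$ is bounded on $\cb^+$.

We have $\det R=z^2+q^2$. Since $m_U$ is unitary a.e.\ on $\rb$, also $R^*R=(z^2+q^2)I$ there, and hence $R^*=\adj R$. By reflection, $R$ is entire and of linear growth. Letting $z\to i\infty$, we see that $R=z+P_U(x,t)$. Here $P_U$ is traceless and anti-Hermitian, with $P_U^2=-q^2I$.

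By its definition, $R$ intertwines the linear systems for $U(x,t)$ and $U(-x,t)$. Comparing powers of $z$ shows that $P_U$ solves the differential equation in \eqref{eq:P}, and that $U(-x,t)=U(x,t)-i(P_U)_{12}$. As $U$ is continuous, $P_U(0,t)$ is diagonal. So it equals $\pm iq\sigma_3$, and by continuity it does not depend on $t$.

To find the sign, apply \eqref{eq:mcompare} with $x_n=0$ to both $u^e$ and $U$. This gives $E_0(0,t,z)\to I$ as $t\to\infty$, whenever $a(z)\ne0$. By \eqref{eq:R}, $P_U(0,t)=P(0,t)=-iq\sigma_3$. Finally, the first column of $Rm_U=\hat m_U(z-i\beta\sigma_3)$ shows that $(P_U)_{11}\to-i\beta$ as $x\to+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemmas \ref{lem:ext} and \ref{lem:Usym}, $U(|x|,t)$ solves \eqref{eq:delta}.

(i) This follows from Theorem \ref{T:line}(i). For $\xi<0$, $U_\xi\to0$ uniformly on $x\ge0$, by Proposition \ref{prop:compare} and uniform continuity.

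(ii) By \eqref{eq:mass} for $u^e$ and for $U$,
$$\|u^e\|_{L^2(\rb^+)}^2-\|U\|_{L^2(\rb^+)}^2=\tfrac12\mu(\rb).$$
Since $\nu$ is even, (ii) follows from \eqref{eq:pyth} with $\Omega=\rb^+$.

(iii) Proposition \ref{prop:compare} with $x_n=0$ gives $u^e(t)-U_0(t)\wto0$. By \eqref{eq:equi} the convergence holds in $L^2_{\rm loc}$. For $H^1$ data, equicontinuity makes it locally uniform. Now let $i\eta$ be an eigenvalue, so that $m_0^+=\gamma m_0^-$ at $i\eta$ with $\gamma\ne0$. The columns of \eqref{eq:sym} at $x=t=0$ read
$$(\eta-q\sigma_3)m_0^\pm=(\eta\mp\beta)\sigma_1\ovl{m_0^\mp}.$$
Hence $\eta-\beta=|\gamma|^2(\eta+\beta)$. If $q\ne0$, this forces $\eta>|q|$. There are finitely many such eigenvalues because $\sum d_j\eta_j<\infty$.

(iv) Let
$$b_k^\pm=\Big(\frac{z\mp1-i/k}{z\mp1+i/k}\Big)^k,\qquad N_k=\frac1{z+i}\begin{pmatrix}b_k^+&0\\0&b_k^-\end{pmatrix}\begin{pmatrix}z&i\\i&z\end{pmatrix}.$$
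The columns of $N_k$ have length at most $1$ and do not vanish in $\cb^+$. Its determinant is the Blaschke product $b_k^+b_k^-\frac{z-i}{z+i}$. So $N_k$ determines norming functions. By Proposition \ref{prop:multi} and Lemma \ref{lem:rigid}, it is the matrix $m_0$ of a finite multisoliton $V_k$, of mass $6$. The classical trace formula \cite{FT}
$$\int_\rb|\partial_xV_k|^2-|V_k|^4=\sum d_j\big(2\eta_j\xi_j^2-\tfrac23\eta_j^3\big)$$
and the Gagliardo--Nirenberg inequality show that $V_k(0)$ is bounded in $H^1$. Let $\phi\in H^1$ be a weak limit.

We have $b_k^\pm\to S_\pm=e^{-2i/(z\mp1)}$. By Lemma \ref{lem:weak},
$$\alpha_+m_\phi^+(0,z)=(zS_+,\ iS_-)^{\mathsf T}/(z+i).$$
The function $\alpha_+$ is inner, since it divides $S_+S_-\frac{z-i}{z+i}$. It divides both entries above, whose inner factors $S_+$ and $S_-$ are coprime. So $\alpha_+=1$. Take $u_0(x)=\phi(|x|)$. Then $m_0^+=m_\phi^+(0,\cdot)$, because this column depends only on the potential on $\rb^+$. As $S_\pm^\#=S_\mp$, \eqref{eq:aA} shows that $a$ is $S_+S_-$ times a rational function. Thus $\mu_{\rm s}$ consists of atoms of size $2$ at $\pm1$.
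\end{proof}

\section{Proof of Theorem \ref{T:ground}}\label{sec:pfground}

On the imaginary axis, \eqref{eq:aA} becomes
$$F(\eta):=(\eta-\beta)a(i\eta)=(\eta-q)|A_1(i\eta)|^2-(\eta+q)|A_2(i\eta)|^2.$$
The right side is real-analytic in $\eta>0$, $q$ and $u_0\in L^2$. The positive zeros of $F$ are the imaginary eigenvalues, together with $\beta$ if $\beta>0$. By Theorem \ref{T:main}(iii), all of them are at least $|q|$. By \eqref{eq:mass}, counting with multiplicity,
\begin{equation}\label{eq:count}
2\sum_{F(\eta)=0}\eta\le\|u_0^e\|_{L^2}^2+\beta+|\beta|=\|u_0\|_{L^2}^2+q+|q|.
\end{equation}

The extension of $v_{\lambda_0}$ is a soliton with eigenvalue $i\lambda_0$ and $\beta=-q$. For it,
$$F(\eta)=(\eta+q)\frac{\eta-\lambda_0}{\eta+\lambda_0},\qquad\|v_{\lambda_0}\|_{L^2}^2=2(\lambda_0-q).$$
The pairs $(q,v_{\lambda_0})$ with $|q|\le\kappa\lambda_0$ form a compact set. So the implicit function theorem gives a simple zero $\lambda_1(u_0)$ of $F$ near $\lambda_0$. It is defined for $\epsilon\le\epsilon_0(\lambda_0,\kappa)$, and its first two derivatives in $u_0$ are bounded uniformly in $q$. In particular $|\lambda_1-\lambda_0|\le C\epsilon$.

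Suppose that $q<0$. Then $F(|q|)=2|q||A_1|^2\ge0$, while $F<0$ at $\eta_*=(1+\kappa)\lambda_0/2$ if $\epsilon_0$ is small. So $F$ has another zero $\lambda_2\in[|q|,\eta_*)$. If $q>0$, simply put $\lambda_2=|q|$ in the next formula. Let $\Sigma$ be the sum of the remaining positive zeros of $F$. In both cases \eqref{eq:count} gives
$$0\le2(\lambda_2-|q|)+2\Sigma\le\Phi(u_0):=\|u_0\|_{L^2}^2+2q-2\lambda_1(u_0).$$
The function $\Phi$ is nonnegative near $v_{\lambda_0}$, vanishes at $v_{\lambda_0}$, and has bounded second derivative. Hence $\Phi\le C\epsilon^2$.

Choose $\chi_0$ so that $\chi_0\lambda_0^{1/2}\le\epsilon_0$ and $C\chi_0^2<2$. Then $\Sigma<|q|$, so there are no remaining zeros. If $\lambda_2=|q|$, then $i\lambda_2$ is not an eigenvalue, by Theorem \ref{T:main}(iii). This proves the statements about the eigenvalues. The convergence to $U_0(|x|,t)$ is Theorem \ref{T:main}(iii).

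If $i\lambda_1$ is the only eigenvalue of $U_0$, then
$$U_0=e^{i(\lambda_1^2t/2+\rho)}\lambda_1\sech\big(\lambda_1(x-x_0)\big)$$
for some constants $\rho$ and $x_0$. Along $t_n=4\pi n/\lambda_1^2$, the $q$-symmetric functions $u^e(t_n)$ converge to $U_0(0)$ in $L^2_{\rm loc}$. So $U_0(0)$ is $q$-symmetric, and it satisfies the Robin condition. This gives $-\lambda_1x_0=\tanh^{-1}(q/\lambda_1)$, that is, $U_0(|x|,t)=e^{i(\lambda_1^2t/2+\rho)}v_{\lambda_1}(x)$. \qed

\begin{thebibliography}{GGM26}

\bibitem[AMT23]{AMT} M.~Alexis, G.~Mnatsakanyan, and C.~Thiele. Quantum signal processing and nonlinear Fourier analysis. arXiv:2310.12683.

\bibitem[BJM18]{BJM} M.~Borghese, R.~Jenkins, and K.~D.~T.-R. McLaughlin. Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35:887--920, 2018.

\bibitem[BKV26]{BKV} R.~Badreddine, R.~Killip, and M.~Visan. Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\rb)$. arXiv:2606.12951.

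\bibitem[BLM20]{BLM} D.~Bilman, L.~Ling, and P.~D. Miller. Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy. {\em Duke Math. J.}, 169:671--760, 2020.

\bibitem[BM19]{BM1} D.~Bilman and P.~D. Miller. A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation. {\em Comm. Pure Appl. Math.}, 72:1722--1805, 2019.

\bibitem[BM24]{BM2} D.~Bilman and P.~D. Miller. General rogue waves of infinite order: exact properties, asymptotic behavior, and effective numerical computation. arXiv:2408.05390.

\bibitem[BT91]{BT} R.~F. Bikbaev and V.~O. Tarasov. Initial-boundary value problem for the nonlinear Schr\"odinger equation. {\em J. Phys. A}, 24:2507--2516, 1991.

\bibitem[Che26]{Ch} X.~Chen. Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS. arXiv:2608.02534.

\bibitem[CP14]{CP} S.~Cuccagna and D.~E. Pelinovsky. The asymptotic stability of solitons in the cubic NLS equation on the line. {\em Appl. Anal.}, 93:791--822, 2014.

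\bibitem[dB68]{dB} L.~de~Branges. {\em Hilbert Spaces of Entire Functions}. Prentice-Hall, 1968.

\bibitem[DH09]{DH} K.~Datchev and J.~Holmer. Fast soliton scattering by attractive delta impurities. {\em Comm. Partial Differential Equations}, 34:1074--1113, 2009.

\bibitem[DP11]{DP} P.~Deift and J.~Park. Long-time asymptotics for solutions of the NLS equation with a delta potential and even initial data. {\em Int. Math. Res. Not.}, 2011:5505--5624. Section numbers refer to arXiv:1006.4909.

\bibitem[Eck23]{Ec} J.~Eckhardt. Long-time asymptotics for the Korteweg--de Vries equation with integrable reflectionless initial data. arXiv:2311.01878.

\bibitem[FT87]{FT} L.~D. Faddeev and L.~A. Takhtajan. {\em Hamiltonian Methods in the Theory of Solitons}. Springer, 1987.

\bibitem[Gar81]{Ga} J.~B. Garnett. {\em Bounded Analytic Functions}. Academic Press, 1981.

\bibitem[GGM26]{GGM} L.~Gassot, P.~G\'erard, and P.~D. Miller. A proof of the soliton resolution conjecture for the Benjamin--Ono equation. arXiv:2601.10488.

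\bibitem[HMZ07]{HMZ} J.~Holmer, J.~Marzuola, and M.~Zworski. Fast soliton scattering by delta impurities. {\em Comm. Math. Phys.}, 274:187--216, 2007.

\bibitem[HZ09]{HZ} J.~Holmer and M.~Zworski. Breathing patterns in nonlinear relaxation. {\em Nonlinearity}, 22:1259--1301, 2009.

\bibitem[Its81]{It} A.~R. Its. Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations. {\em Soviet Math. Dokl.}, 24:452--456, 1981.

\bibitem[Kam96]{Ka} S.~Kamvissis. Long time behavior for the focusing nonlinear Schroedinger equation with real spectral singularities. {\em Comm. Math. Phys.}, 180:325--341, 1996.

\bibitem[KVZ18]{KVZ} R.~Killip, M.~Visan, and X.~Zhang. Low regularity conservation laws for integrable PDE. {\em Geom. Funct. Anal.}, 28:1062--1090, 2018.

\bibitem[LeL21]{LeL} J.~M. Lee and J.~Lenells. The Robin problem for the nonlinear Schr\"odinger equation on the half-line. arXiv:2111.02629.

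\bibitem[Li25]{Li} Y.~Li. Asymptotic stability of solitary waves for the 1D focusing cubic Schr\"odinger equation. arXiv:2510.17763.

\bibitem[LiL24]{LiL} Y.~Li and J.~L\"uhrmann. Asymptotic stability of solitary waves for the 1D focusing cubic Schr\"odinger equation under even perturbations. arXiv:2408.15427.

\bibitem[Pol24]{Po} A.~Poltoratski. Pointwise convergence of the non-linear Fourier transform. {\em Ann. of Math.}, 199:741--793, 2024.

\bibitem[Rem11]{Re} C.~Remling. The absolutely continuous spectrum of Jacobi matrices. {\em Ann. of Math.}, 174:125--171, 2011.

\bibitem[Tsu87]{Ts} Y.~Tsutsumi. $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups. {\em Funkcial. Ekvac.}, 30:115--125, 1987.

\bibitem[WCF21]{WCF} Z.~Wang, M.~Chen, and E.~Fan. Long time asymptotics for the focusing nonlinear Schr\"odinger equation in the solitonic region with the presence of high-order discrete spectrum. arXiv:2104.07301.

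\bibitem[Zho89]{Zh} X.~Zhou. Direct and inverse scattering transforms with arbitrary spectral singularities. {\em Comm. Pure Appl. Math.}, 42:895--938, 1989.

\bibitem[ZS72]{ZS} V.~E. Zakharov and A.~B. Shabat. Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. {\em Soviet Physics JETP}, 34:62--69, 1972.

\end{thebibliography}

\end{document}
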